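\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\xX}{\mathcal X}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Actions of free groups with prescribed conjugacy classes]
{Smooth actions of free groups on spheres with prescribed conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$ and let $G$ be the identity component of the group of smooth
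diffeomorphisms of $S^n$. Let $w_1,\dots,w_k$ be elements of a free group $F$,
none a proper power and no two conjugate up to inversion. We prove that $G$ has
an explicit open and dense subset such that, for any $f_1,\dots,f_k$ in it, some
homomorphism $F\to G$ sends each $w_i$ to a conjugate of $f_i$. The conditions on
the words are necessary. We also prove that $G$ is the square of one of its
conjugacy classes, and that every nontrivial word has width at most two in $G$.
This settles the analogues for $G$ of Thompson's conjecture and of Waring's
problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An action of a free group on a manifold attaches to each word a conjugacy class
of diffeomorphisms, that is, a smooth dynamical system up to a change of
coordinates. One may ask what the systems attached to different words have to do
with each other. For linear actions they are tightly linked: in
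$\operatorname{SL}_2(\mathbb C)$ the traces of $x$, $y$ and $xy$ determine the
trace of every word in $x$ and $y$. We show that for smooth actions on a sphere of
dimension at least three there is, generically, no link beyond the obvious ones.
Finitely many words can be made smoothly conjugate to diffeomorphisms chosen in
advance and independently of one another.

Throughout the paper $n\geq 3$, $S=S^n$, and $G=\Diff_0(S)$ is the identity
component of the group of $C^\infty$ diffeomorphisms of $S$, with the $C^\infty$
topology. We write $f\sim g$ if $f$ and $g$ are conjugate in $G$. Let $F$ be the
free group on $x_1,\dots,x_d$, where $d\geq2$. Elements $w_1,\dots,w_k\in F$ are
\emph{independent} if none of them is trivial or a proper power, and $w_i$ is not
conjugate to $w_l^{\pm1}$ when $i\neq l$.

We say that $f\in G$ is \emph{$N$-mobile} if some point $z$ can be joined to $f(z)$
by a path containing no periodic point of $f$ of period at most $N$. We say that
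$f$ is \emph{mobile} if it is $N$-mobile for every $N$. Both properties are
invariant under conjugation and inversion. The $N$-mobile elements form an open
subset of $G$, which is dense by the Kupka--Smale theorem. An element with
countably many periodic points is mobile. So is every time-one map of a flow which
has infinite order, for instance every rotation of infinite order.

\begin{theorem}
\label{thm:main}
Let $w_1,\dots,w_k\in F$ be independent. There exists $N$ such that, for any
$N$-mobile $f_1,\dots,f_k\in G$, there is a homomorphism $\rho:F\to G$ with
$$\rho(w_i)\sim f_i\qquad\text{for }i=1,\dots,k.$$
If the words are not independent, the tuples $(f_1,\dots,f_k)$ for which such a
homomorphism exists are not dense in $G^k$.
\end{theorem}

Some hypothesis on the $f_i$ is needed, and $N$ has to depend on the words.
Indeed, $x_1$, $x_2$ and $x_1^mx_2$ are independent and a rotation of order $m$ is
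$(m-1)$-mobile, but if $f_1$ is such a rotation then necessarily $f_2\sim f_3$.
For the words $x_1$, $x_2$ and $x_1x_2$, however, one of the three classes can be
any nontrivial class.

\begin{theorem}
\label{thm:product}
If $g,h\in G$ are mobile, then every $f\in G\setminus\{1\}$ is the product of a
conjugate of $g$ and a conjugate of $h$.
\end{theorem}

For example, every $f\neq1$ is a product of two conjugates of any given rotation
of infinite order. For $w\in F$ put $w(G)=\{w(a)\mid a\in G^d\}$. The \emph{width}
of $w$ is the least $m$ such that every element of the subgroup generated by
$w(G)$ is a product of $m$ elements of $w(G)^{\pm1}$.

\begin{corollary}
\label{cor:words}
\begin{enumerate}
\item If $w\neq1$ is not a proper power, then $w(G)$ contains an open and dense
subset of $G$ which includes all mobile elements. If moreover $w$ is not conjugate
to any $x_p^{\pm1}$, then for any mobile $f,g_1,\dots,g_d$ the equation
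$w(a_1,\dots,a_d)=f$ has a solution with $a_p\sim g_p$ for all $p$.
\item The conjugacy class $C$ of the dilation $x\mapsto 2x$ of
$\RR^n\cup\{\infty\}$ satisfies $C^2=G$.
\item For any nontrivial $v,w\in F$ we have $v(G)\,w(G)=G$. Every nontrivial
proper power has width exactly two.
\end{enumerate}
\end{corollary}

The three statements have well known models. The first corresponds to Borel's
theorem that word maps on semisimple algebraic groups are dominant \cite{Bo}. The
second is what Thompson conjectured for nonabelian finite simple groups (see
\cite{EG}), and it implies that every element is a commutator. The third
corresponds to the solution of Waring's problem for large finite simple groups by
Larsen, Shalev and Tiep \cite{LST}. See \cite{GKP} for a survey. Independent words
also appear in Wise's omnipotence theorem \cite{W}, which prescribes their orders
in a finite quotient up to a common factor.

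Much less was known for $G$. It is simple, by a theorem of Thurston \cite{Th}.
Burago, Ivanov and Polterovich \cite{BIP} proved that its elements are products of
four commutators; see also Tsuboi \cite{T1}. Tsuboi \cite{T2} proved that every
element is a product of at most twelve conjugates of $g^{\pm1}$, for any $g\neq1$.
This bounds the width of every word by twelve. For mobile $g$, Theorem
\ref{thm:product} replaces twelve by the optimal value two.

More is known when no differentiability is required. Words which are not proper
powers are surjective on infinite symmetric groups, by work of Lyndon and of
Dougherty and Mycielski \cite{DM}. Tsuboi \cite{T3} proved that every element of
$\Homeo_0(S^n)$ is a commutator, and Bhat and Vlamis \cite{BV} posed the problem of
characterising the words of width one in that group. Arguments for homeomorphisms
typically repeat a correction in infinitely many shrinking balls, which destroys
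smoothness. Our constructions involve only finitely many corrections.

Corollary \ref{cor:words} does not completely solve the smooth version of the
problem of Bhat and Vlamis. What is left is the following.

\smallskip
\noindent{\bf Problem A.} Let $w\neq1$ not be a proper power. Does $w(G)$ also
contain all the elements which are not mobile, for example all involutions?

\subsection{Main ideas of the proof}
We start with a Schottky action of $F$ on $S$, in which each $w_i$ acts as a
dilation $c_i$. We join the source of $c_i$ to its sink by an invariant arc $K_i$.
Since $n\geq3$ and the words are independent, the arcs can be chosen so that their
distinct translates are disjoint.

On $S\setminus K_i$ the map $c_i$ is a translation of $\RR^n$. A mobile
diffeomorphism is also a translation near a suitable long arc. Hence $f_i$ has a
conjugate which agrees with $c_i$ outside a thin ball around $K_i$, and we put the
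difference into one of the generators. Every other occurrence of that generator,
in any of the words, then produces an error. The errors are supported in balls
which wander under the word concerned.

Corrections placed along an orbit of balls do not change the conjugacy class if
their ordered product is trivial. We write each error as a product of two
commutators and insert the eight factors of its inverse in eight small balls. These
insertions again affect all occurrences of the generator. The main point is that
the conjugates of the $f_i$ can be chosen beforehand so that their orbits visit the
relevant balls in any order we like. One orbit collects the eight factors in the
order which cancels the error. Each of the others collects a factor and then its
inverse.

Section \ref{s:balls} contains preliminaries, and the conjugates of the $f_i$ are
constructed in Section \ref{s:slits}. Section \ref{s:systems} carries out the
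cancellation in a form which covers both theorems. These are proved in Sections
\ref{s:proof-main} and \ref{s:proof-product}. A general position lemma is deferred
to the first appendix, and the second one lists the notation.

\section{Balls and towers}
\label{s:balls}

\subsection{Preliminaries}
Let $\DD\subset\RR^n$ be the closed unit disk. A \emph{parametrised ball} in an
oriented $n$-manifold is an orientation preserving smooth embedding $\theta$ of
$\DD$. Its image $|\theta|$ is a \emph{ball}. Let $H$ be the group of
diffeomorphisms of $\DD$ which are isotopic to the identity by an isotopy with
compact support in $\Int\DD$. If $\theta$ is a parametrised ball in $S$ and
$\beta\in H$, we denote by $\theta_*\beta\in G$ the extension of
$\theta\beta\theta^{-1}$ by the identity.

We use the disk theorem of Palais and Cerf in the following form
\cite[Chap.~8, \S3]{Hi}.

\begin{theorem}
\label{thm:disk}
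Let $(\theta_a)$ and $(\theta'_a)$ be finite families of parametrised balls in a
connected oriented $n$-manifold without boundary, each family having pairwise
disjoint images. There is a compactly supported isotopy from the identity to a
diffeomorphism $\phi$ with $\phi\theta_a=\theta'_a$ for all $a$.
\end{theorem}

In particular, the closure of the complement of a ball in $S$ is a ball, and an
orientation preserving embedding into $S$ of a ball of $S$ extends to an element
of $G$. The next fact is also standard.

\begin{lemma}
\label{lemma:support}
If $\psi\in G$ is supported in $\Int|\theta|$, then $\psi\in\theta_*H$.
\end{lemma}
\begin{proof}
Choose a ball $B$ which misses the support of $\psi$ and whose interior contains
$S\setminus\Int|\theta|$. Restriction to $B$ is a fibration from $\Diff^+(S)$ to
the space of orientation preserving embeddings of $B$ in $S$. The base is homotopy
equivalent to the oriented frame bundle of $S$, so the subgroup $\SO(n+1)$ maps to
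it by a homotopy equivalence. Hence the fibration is onto on $\pi_1$, and $\pi_0$
of the fibre injects in $\pi_0\Diff^+(S)$. Therefore $\psi$ is isotopic to the
identity relative to $B$.
\end{proof}

The deepest result we need is the following one, which rests on Thurston's
theorem \cite{Th}.

\begin{theorem}[{\cite[Theorem 1.18]{BIP}, \cite{T1}}]
\label{thm:two}
Every element of $H$ is a product of two commutators
$[\beta,\beta']=\beta\beta'\beta^{-1}\beta'^{-1}$ of elements of $H$.
\end{theorem}

\subsection{Towers}
A \emph{tower} for $f\in G$ is a sequence of parametrised balls
$\theta,f\theta,\dots,f^m\theta$ with pairwise disjoint images, called its
\emph{levels}. The next lemma is a form of a classical trick; compare
\cite[\S2.2]{BIP}.

\begin{lemma}
\label{lemma:tower}
Let $(f^\nu\theta_s)_{0\leq\nu\leq m_s}$ be finitely many pairwise disjoint towers
for $f$. Let $\beta_{s,\nu}\in H$ satisfy $\beta_{s,m_s}\cdots\beta_{s,0}=1$ for
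each $s$, and put $e=\prod_{s,\nu}(f^\nu\theta_s)_*\beta_{s,\nu}$. Then
$fe\sim f$.
\end{lemma}
\begin{proof}
Put $\kappa_{s,0}=1$, $\kappa_{s,\nu+1}=\beta_{s,\nu}\kappa_{s,\nu}$, and
$$\kappa=\prod_s\prod_{\nu=0}^{m_s}(f^\nu\theta_s)_*\kappa_{s,\nu}\in G.$$
For $\nu<m_s$, both $fe\kappa$ and $\kappa f$ send $f^\nu\theta_s(x)$ to
$f^{\nu+1}\theta_s(\kappa_{s,\nu+1}x)$. If $z$ lies in a top level or outside the
towers, then $e\kappa(z)=z$. Also $\kappa f(z)=f(z)$, because $f(z)$ lies in no
level with $\nu\geq1$. Thus $fe\kappa=\kappa f$.
\end{proof}

\section{Slits and the conjugates of a mobile diffeomorphism}
\label{s:slits}

\subsection{Slits}
Let $\tau(x,y)=(x,y+1)$ be the unit translation of $\RR^{n-1}\times\RR$.

\begin{definition}
A \emph{slit} of $c\in G$ is a compact set $K\subset S$ with $c(K)=K$ for which
there is a diffeomorphism $\phi:S\setminus K\to\RR^{n-1}\times\RR$ satisfying
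$\phi c=\tau\phi$. An indexed family $(X_a)$ of nonempty compact subsets of
$S\setminus K$ is \emph{separated} for $(c,K)$ if the sets $c^\nu X_a$, for
distinct pairs $(\nu,a)$ with $\nu\in\ZZ$, are disjoint.
\end{definition}

Composing with a reflection of $\RR^{n-1}$, we always take $\phi$ orientation
preserving. Two remarks will be used below.

First, every neighborhood of a slit $K$ contains a ball with $K$ in its interior:
take the closure of $S\setminus\phi^{-1}(B)$ for a large round ball $B$.

Second, a finite separated family remains separated when its members are replaced
by small enough compact neighborhoods. This is because a compact subset of $\RR^n$
meets only finitely many of its translates by powers of $\tau$.

\subsection{Prescribing the order of visits}
Let $B_\eta\subset\RR^{n-1}$ be the open ball of radius $\eta$ about $0$. The next
lemma provides a thickened translation arc, in the sense of Brouwer, to which
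certain orbits return at given places. It is proved in Appendix \ref{s:arcs}.

\begin{lemma}
\label{lemma:arc}
Let $L\geq1$ and $r\geq0$ be integers, and let $y_{s,t}\in(0,1)$ be distinct
numbers, where $1\leq s\leq m$ and $0\leq t\leq r_s\leq r$. If $f\in G$ is
$(r+1)L$-mobile, there are $\eta>0$ and an orientation preserving embedding
$E:B_\eta\times(0,L)\to S$ such that $E\tau=fE$ wherever both sides are defined,
and
$$E(0,y_{s,t})=f^{tL}E(0,y_{s,0})\qquad\text{for all }s,t.$$
\end{lemma}

\begin{proposition}
\label{prop:visits}
Let $K$ be a slit of $c$ and let $R\subset S\setminus K$ be compact. For
$1\leq s\leq m$ let $(\theta_{s,0},\dots,\theta_{s,r_s})$ be a list of parametrised
balls, and assume that the family of all the $|\theta_{s,t}|$ is separated for
$(c,K)$. There exists $N$ such that every $N$-mobile $f$ has a conjugate $\hat f$
with the following properties.
\begin{enumerate}
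\item $\hat f=c$ on $R$.
\item There are integers $0=\nu_{s,0}<\nu_{s,1}<\dots<\nu_{s,r_s}$ such that
$\theta_{s,t}=\hat f^{\nu_{s,t}}\theta_{s,0}$.
\item The sequences $(\hat f^\nu\theta_{s,0})_{0\leq\nu\leq\nu_{s,r_s}}$ are
pairwise disjoint towers for $\hat f$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose pairwise disjoint parametrised balls $\iota_{s,t}$ in
$\RR^{n-1}\times(0,1)$. The maps $\phi\theta_{s,t}$ project to pairwise disjoint
parametrised balls in $\RR^{n-1}\times\RR/\ZZ$. We apply Theorem \ref{thm:disk}
there and lift the isotopy. This changes $\phi$ so that
$$\phi\theta_{s,t}=\tau^{k_{s,t}}\iota_{s,t}$$
for some integers $k_{s,t}$. After composing $\phi$ with a power of $\tau$, we can
choose an integer $L$ such that
$$\Omega=\phi^{-1}(\RR^{n-1}\times(0,L))$$
contains $R$, $c(R)$ and all the $|\theta_{s,t}|$. Then $0\leq k_{s,t}<L$. Choose
$r\geq0$ with $r\geq r_s$ for all $s$, and put $N=(r+1)L$.

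Let $f$ be $N$-mobile. Choose distinct numbers $y_{s,t}\in(0,1)$ and take $E$ from
Lemma \ref{lemma:arc}. If $\iota'_{s,0}$ is a small enough parametrised ball
centered at $(0,y_{s,0})$, the maps
$$\iota'_{s,t}=E^{-1}f^{tL}E\,\iota'_{s,0}$$
are well defined, pairwise disjoint parametrised balls in $B_\eta\times(0,1)$.

There is an orientation preserving diffeomorphism
$\Psi:\RR^{n-1}\times\RR\to B_\eta\times\RR$ which commutes with $\tau$, maps
$\RR^{n-1}\times(0,L)$ onto $B_\eta\times(0,L)$, and satisfies
$\Psi\iota_{s,t}=\iota'_{s,t}$. To construct it, compress the first factor
radially, apply Theorem \ref{thm:disk} in $B_\eta\times(0,1)$, and extend the
resulting compactly supported diffeomorphism periodically.

Since $\Omega$ is diffeomorphic to $\RR^n$, some ball in $\Omega$ contains $R$,
$c(R)$ and all the $|\theta_{s,t}|$. Let $h\in G$ agree with $E\Psi\phi$ on that
ball, and put $\hat f=h^{-1}fh$. On $R$ we have $hc=E\tau\Psi\phi=fh$, which is
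(1). Next,
$$h\theta_{s,t}=E\tau^{k_{s,t}}\iota'_{s,t}=f^{k_{s,t}+tL}E\iota'_{s,0}.$$
So (2) holds with $\nu_{s,t}=k_{s,t}+tL-k_{s,0}$, which is strictly increasing in
$t$. Finally, for $0\leq t\leq r_s$ and $0\leq\nu<L$ we have
$f^{tL+\nu}E\iota'_{s,0}=E\tau^\nu\iota'_{s,t}$. These balls are pairwise disjoint
because $E$ is injective, and they include the images under $h$ of all the balls
in (3).
\end{proof}

\section{The systems $W_1,\dots,W_k$}
\label{s:systems}

\subsection{Admissible systems}
In this section $d\geq1$ is arbitrary. A \emph{system} is a collection of maps
$W_1,\dots,W_k:G^d\to G$ of the form
\begin{equation}
\label{eq:system}
W_i(\alpha)=c_i\prod_{j\in J_i}u_j^{-1}\alpha_{p(j)}^{\epsilon_j}u_j .
\end{equation}
Here the $J_i$ are disjoint finite ordered sets, $c_i,u_j\in G$,
$p(j)\in\{1,\dots,d\}$ and $\epsilon_j=\pm1$. Each $J_i$ is required to have a
marked element $j_i$ with $u_{j_i}=1$ and $\epsilon_{j_i}=1$. We put $p_i=p(j_i)$
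and
$$I_i=\{(j,l)\mid j\in J_i,\ 1\leq l\leq k,\ p(j)=p_l\}\setminus\{(j_i,i)\}.$$
The variable $\alpha_{p_l}$ will be used to adjust $W_l$. The set $I_i$ indexes the
side effects of these adjustments on $W_i$.

\begin{definition}
\label{def:admissible}
The system is \emph{admissible} if there exist pairwise disjoint slits $K_i$ of the
$c_i$, subsets $\xX_i$ of $\{u_j^{-1}K_l\mid(j,l)\in I_i\}$, and pairwise disjoint
infinite sets $Q_1,\dots,Q_d\subset S\setminus\bigcup_lK_l$, such that for each
$i$:
\begin{enumerate}
\item[(A1)] for every $(j,l)\in I_i$ there are $X\in\xX_i$ and $\nu\geq0$ with
$u_j^{-1}K_l=c_i^\nu X$;
\item[(A2)] the sets $X\in\xX_i$, together with the points $u_j^{-1}(q)$ indexed by
$j\in J_i$ and $q\in Q_{p(j)}$, form a separated family for $(c_i,K_i)$.
\end{enumerate}
\end{definition}

\subsection{Solving an admissible system up to conjugacy}

\begin{proposition}
\label{prop:solve}
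For every admissible system there exists $N$ such that, given $N$-mobile
$f_1,\dots,f_k\in G$, some $\alpha\in G^d$ satisfies $W_i(\alpha)\sim f_i$ for all
$i$.
\end{proposition}
\begin{proof}
We treat $\xX_1,\dots,\xX_k$ as disjoint index sets. Let $M\geq0$ be an upper bound
for the exponents $\nu$ in (A1).

\smallskip
\noindent{\it Step 1: the balls.}
For each $l$ and each $X\in\xX_l$ choose a parametrised ball $\theta_X$ with
$X\subset\Int|\theta_X|$. Choose also eight parametrised balls
$\delta^{\pm}_{X,t}$, $1\leq t\leq4$, centered at points of $Q_{p_l}$, never using
a center twice. By (A2) and the two remarks on slits, these can be taken so small
that:
\begin{itemize}
\item the balls $|\delta^\pm_{X,t}|$ are pairwise disjoint and miss all the $K_l$;
\item for each $i$, the following balls form a separated family for $(c_i,K_i)$:
\begin{equation}
\label{eq:family}
|\theta_X|\quad(X\in\xX_i),\qquad
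|u_j^{-1}\delta^\pm_{X,t}|\quad(j\in J_i,\ X\in\xX_l,\ p(j)=p_l).
\end{equation}
\end{itemize}
Let $T_i$ be the union of the balls (\ref{eq:family}) and of the balls
$|c_i^\nu\theta_X|$ with $X\in\xX_i$ and $0\leq\nu\leq M$. It is a compact subset of
$S\setminus K_i$.

Next choose pairwise disjoint balls $P_l$ with $K_l\subset\Int P_l$. We take $P_l$
so close to $K_l$ that it misses $T_l$ and all the $|\delta^\pm_{X,t}|$, and that
\begin{equation}
\label{eq:inside}
u_j^{-1}P_l\subset\Int|c_i^\nu\theta_X|
\end{equation}
whenever $(j,l)\in I_i$ and $X,\nu$ are given by (A1). Put
$R_i=S\setminus\Int P_i$. This is a compact subset of $S\setminus K_i$ which
contains $T_i$.

\smallskip
\noindent{\it Step 2: the conjugates.}
Fix $i$. We arrange the parametrised balls in (\ref{eq:family}) into lists. For
each $X\in\xX_i$ we form the long list
\begin{equation}
\label{eq:long}
(\theta_X,\ \delta^-_{X,2},\delta^-_{X,1},\delta^+_{X,2},\delta^+_{X,1},\
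\delta^-_{X,4},\delta^-_{X,3},\delta^+_{X,4},\delta^+_{X,3}).
\end{equation}
For each $(j,l)\in I_i$, $X\in\xX_l$ and $1\leq t\leq 4$ we form the short list
\begin{equation}
\label{eq:short}
(u_j^{-1}\delta^+_{X,t},\ u_j^{-1}\delta^-_{X,t}).
\end{equation}
Since $u_{j_i}=1$, every ball in (\ref{eq:family}) occurs exactly once. Apply
Proposition \ref{prop:visits} to $c_i$, $K_i$, $R_i$ and these lists. Let $N$ be
the largest of the $k$ resulting integers.

Given $N$-mobile $f_1,\dots,f_k$, we obtain conjugates $\hat f_i$ and, for each
$i$, pairwise disjoint towers for $\hat f_i$, one for each list. Since
$\hat f_i=c_i$ on $T_i$, we have $\hat f_i^\nu\theta_X=c_i^\nu\theta_X$ for
$X\in\xX_i$ and $0\leq\nu\leq M$. By separation, none of these balls is one of the
last eight entries of (\ref{eq:long}). So they are the first $M+1$ levels of the
tower of (\ref{eq:long}), and those eight entries come after them.

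\smallskip
\noindent{\it Step 3: the first correction.}
The element $\psi_l=c_l^{-1}\hat f_l\in G$ is supported in $P_l$. Put
$$\alpha^0_p=\prod_{l:\,p_l=p}\psi_l,$$
a product of commuting factors. Substituting in (\ref{eq:system}) expresses
$W_i(\alpha^0)$ as $c_i$ times a product of factors
$u_j^{-1}\psi_l^{\epsilon_j}u_j$. The factor with $(j,l)=(j_i,i)$ is $\psi_i$. By
(\ref{eq:inside}) and Lemma \ref{lemma:support}, each of the others belongs to a
group $(c_i^\nu\theta_X)_*H$ with $X\in\xX_i$ and $0\leq\nu\leq M$. The balls
$|c_i^\nu\theta_X|$ are pairwise disjoint and miss $P_i$. Collecting the factors
supported in each of them, we get
\begin{equation}
\label{eq:first}
W_i(\alpha^0)=\hat f_i\prod_{X\in\xX_i}\prod_{\nu=0}^M(c_i^\nu\theta_X)_*e_{X,\nu}
\qquad\text{with }e_{X,\nu}\in H.
\end{equation}

\smallskip
\noindent{\it Step 4: the second correction.}
By Theorem \ref{thm:two}, for each $X$ there are
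$\beta_{X,1},\dots,\beta_{X,4}\in H$ with
\begin{equation}
\label{eq:cancel}
[\beta_{X,3},\beta_{X,4}]\,[\beta_{X,1},\beta_{X,2}]\,e_{X,M}\cdots e_{X,0}=1.
\end{equation}
Define
$$\alpha_p=\alpha_p^0\prod_{l:\,p_l=p}\ \prod_{X\in\xX_l}\ \prod_{t=1}^4
(\delta^+_{X,t})_*\beta_{X,t}\cdot(\delta^-_{X,t})_*\beta_{X,t}^{-1}.$$
All the factors have disjoint supports. In $W_i(\alpha)$ the new ones contribute
$$(u_j^{-1}\delta^\pm_{X,t})_*\beta_{X,t}^{\pm\epsilon_j}
\qquad(j\in J_i,\ X\in\xX_l,\ p(j)=p_l).$$
The supports of these elements miss each other, $P_i$, and the balls in
(\ref{eq:first}). Hence $W_i(\alpha)$ is $W_i(\alpha^0)$ times their product.

Thus $W_i(\alpha)=\hat f_ie$, where $e$ is a product of elements of $H$ placed on
levels of the towers of Step 2. Along the tower of (\ref{eq:short}) their ordered
product is $\beta_{X,t}^{-\epsilon_j}\beta_{X,t}^{\epsilon_j}=1$. Along the tower
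of (\ref{eq:long}) it is the left hand side of (\ref{eq:cancel}). Lemma
\ref{lemma:tower} gives $W_i(\alpha)\sim\hat f_i\sim f_i$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{s:proof-main}

\subsection{A Schottky action and its slits}
\label{ss:schottky}
Identify $S$ with $\RR^n\cup\{\infty\}$, and write the points of $\RR^n$ as
$(x,r\xi)$ with $x\in\RR$, $r\geq0$ and $\xi\in S^{n-2}$. Let $\PSL_2(\RR)$ act on
$x+r\sqrt{-1}$ in the usual way, leaving $\xi$ unchanged. This is an action by
M\"obius transformations, and it embeds $\PSL_2(\RR)$ in $G$. It preserves the
circle $\Lambda=\{r=0\}\cup\{\infty\}$. The complement $V=S\setminus\Lambda$ is the
product of the hyperbolic plane and $S^{n-2}$.

We identify $F$ with a Schottky subgroup of $\PSL_2(\RR)$, and hence with a
subgroup of $G$. Then $F$ acts freely and properly discontinuously on $V$. Each
nontrivial element of $F$ is conjugate under $\PSL_2(\RR)$ to a dilation of
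$\RR^n$. Its two fixed points lie in $\Lambda$ and have cyclic stabilisers in $F$.

\begin{lemma}
\label{lemma:schottky}
If $w_1,\dots,w_k$ are independent, they have slits $K_1,\dots,K_k$, each the union
of two fixed points and a smooth curve in $V$, with the following property. If
$\gamma\in F$ and $K_i\cap\gamma K_l\neq\emptyset$, then $l=i$ and
$\gamma\in\la w_i\ra$.
\end{lemma}
\begin{proof}
Take coordinates in which $w_i$ is a dilation, and an open ray from $0$ to $\infty$
contained in $V$. Its closure is a slit of $w_i$, since its complement is
$(S^{n-1}\setminus\{\mathrm{pt}\})\times\RR$ in logarithmic polar coordinates. The
ray projects to an embedded circle in
$$V/\la w_i\ra\subset(\RR^n\setminus\{0\})/\la w_i\ra,$$
and then to a loop in the $n$-manifold $V/F$.

Since $n\geq3$, an arbitrarily $C^1$-small perturbation makes these $k$ loops
embedded and pairwise disjoint. Lift the perturbation to the covering space
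$V/\la w_i\ra$. The perturbed circle is ambient isotopic to the original one in
$(\RR^n\setminus\{0\})/\la w_i\ra$. The isotopy lifts to an isotopy of
$\RR^n\setminus\{0\}$ commuting with $w_i$. Hence the preimage $\lambda_i$ of the
perturbed circle, together with the two fixed points, is a slit $K_i$.

Suppose $z\in K_i\cap\gamma K_l$. If $z\in V$, then $l=i$ because the loops are
disjoint. As the $i$-th loop is embedded, the points $z$ and $\gamma^{-1}z$ of
$\lambda_i$ differ by a power of $w_i$. The action on $V$ is free, so
$\gamma\in\la w_i\ra$.

If $z\in\Lambda$, then $w_i$ and $\gamma w_l\gamma^{-1}$ belong to the cyclic
stabiliser of $z$. Neither is a proper power, so
$\gamma w_l\gamma^{-1}=w_i^{\pm1}$, and $l=i$ by independence. A maximal cyclic
subgroup of a free group is its own normaliser, so again $\gamma\in\la w_i\ra$.
\end{proof}

\subsection{Independent words}
Assume that $w_1,\dots,w_k$ are independent. We may replace $w_i$ by a conjugate,
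and $(w_i,f_i)$ by $(w_i^{-1},f_i^{-1})$. So we assume that each $w_i$ is
cyclically reduced and ends with a letter of exponent $+1$.

Fix $i$ and write $w_i=y_\ell\cdots y_1$, with $y_j=x_{p(j)}^{\epsilon_j}$ and
$\epsilon_1=1$. Put $v_0=1$, $v_j=y_j\cdots y_1$, and
$$u_j=v_{j-1}\quad\text{if }\epsilon_j=1,\qquad
u_j=v_j\quad\text{if }\epsilon_j=-1.$$
These are the elements which appear in the Fox derivatives of $w_i$. For
$\alpha\in G^d$ let $\rho_\alpha:F\to G$ be the homomorphism sending $x_p$ to
$x_p\alpha_p$. Computing $\rho_\alpha(v_j)$ by induction on $j$ gives
$$\rho_\alpha(w_i)=w_i\,
(u_\ell^{-1}\alpha_{p(\ell)}^{\epsilon_\ell}u_\ell)\cdots
(u_1^{-1}\alpha_{p(1)}^{\epsilon_1}u_1).$$
So the maps $W_i(\alpha)=\rho_\alpha(w_i)$ form a system, with $c_i=w_i$ and with
the last letter of each word marked.

We claim that
\begin{equation}
\label{eq:cosets}
u_j\la w_i\ra\neq u_{j'}\la w_i\ra\qquad
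\text{if }j,j'\in J_i,\ j\neq j',\ p(j)=p(j').
\end{equation}
Suppose that $v_a\la w_i\ra=v_b\la w_i\ra$ with $a<b$. Then $v_bv_a^{-1}$ is a
reduced word of length $b-a$ conjugate to a nonzero power of $w_i$. This forces
$(a,b)=(0,\ell)$. So if (\ref{eq:cosets}) failed, either $u_j=u_{j'}=v_a$ for some
$a$, or $\{u_j,u_{j'}\}=\{v_0,v_\ell\}$. In the first case $y_{a+1}=y_a^{-1}$, and
in the second $y_\ell=y_1^{-1}$. Both are impossible, as $w_i$ is cyclically
reduced.

We now check that the system is admissible, using the slits of Lemma
\ref{lemma:schottky}. They are pairwise disjoint, and any two of their translates
by $F$ are equal or disjoint. Let $(j,l)\in I_i$. Then $u_j^{-1}K_l$ misses $K_i$:
this is clear if $l\neq i$, and follows from (\ref{eq:cosets}) if $l=i$. No nonzero
power of $w_i$ preserves $u_j^{-1}K_l$, since $\tau^\nu$ preserves no nonempty
compact set when $\nu\neq0$. Group the finitely many sets $u_j^{-1}K_l$ according
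to their $\la w_i\ra$-orbits, and let $\xX_i$ consist of the earliest member of
each group. Then (A1) holds and $\xX_i$ is separated.

Choose disjoint countably infinite sets $Q_1,\dots,Q_d\subset V$ whose points lie
in pairwise distinct $F$-orbits, none of which meets a slit $K_l$. If
$$w_i^\nu u_j^{-1}(q)=w_i^{\nu'}u_{j'}^{-1}(q'),\qquad
q\in Q_{p(j)},\quad q'\in Q_{p(j')},$$
then $q=q'$, so $p(j)=p(j')$. Freeness of the action and (\ref{eq:cosets}) give
$j=j'$ and $\nu=\nu'$. These points lie in no translate of a slit, so (A2) holds.
Proposition \ref{prop:solve} now yields the first statement of Theorem
\ref{thm:main}, with $\rho=\rho_\alpha$.

\subsection{Words which are not independent}
\label{ss:converse}
We first recall why the $m$-th powers are not dense in $G$ when $m\geq2$. Consider
the $f\in G$ such that all fixed points of $f^m$ are nondegenerate, and some orbit
of least period $m$ has a value of $\det Df^m$ which is taken at no other fixed
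point of $f^m$. They form an open set. This set is nonempty: start with a
diffeomorphism having a hyperbolic orbit of period $m$, apply the Kupka--Smale
theorem, and perturb near that orbit.

If such an $f$ were equal to $u^m$, then $u$ would commute with $f$ and so preserve
the distinguished orbit. It would act on it as a power of the $m$-cycle induced by
$f$. Then $u^m$ would act trivially on the orbit, a contradiction.

This proves the second statement of Theorem \ref{thm:main} when some $w_i$ is
trivial or a proper power. If $w_i$ is conjugate to $w_l^{\pm1}$ with $i\neq l$,
then the existence of $\rho$ forces $f_i$ and $f_l$ to have the same number of
fixed points. This also fails on a nonempty open subset of $G^k$. \qed

\section{Proofs of Theorem \ref{thm:product} and Corollary \ref{cor:words}}
\label{s:proof-product}

Given $f$, we look for $b$ such that both $b$ and $fb$ send the complement of one
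ball onto another ball. Maps of this kind are also the starting point of
\cite{T3}.

\subsection{Slits in a prescribed open set}

\begin{lemma}
\label{lemma:dumbbell}
Let $B^-,B^+\subset S$ be disjoint balls, and let $c\in G$ satisfy
$c(S\setminus\Int B^-)=B^+$. Let $O$ be a connected open set containing both balls,
and let $Y$ be a finite union of compact smooth arcs. There are a compact smooth
arc $\sigma\subset O\setminus Y$ and a slit $K$ of $c$ with
$$K\subset\Int B^-\cup\sigma\cup\Int B^+.$$
\end{lemma}
\begin{proof}
Let $\Delta=S\setminus\Int(B^-\cup B^+)$. By Theorem \ref{thm:disk} applied in $O$,
a diffeomorphism supported in $O$ takes $B^\pm$ to two round balls inside a small
round ball contained in $O$. The region between two round balls is a product in
which the shortest segment joining them is vertical. So we can identify $\Delta$
with $S^{n-1}\times[0,1]$ in such a way that $\partial B^-=S^{n-1}\times\{0\}$ and
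some vertical segment lies in $O$.

A neighborhood of $\partial B^+=c(\partial B^-)$ also lies in $O$. Hence there is a
smooth path $[0,1]\to S^{n-1}$ whose graph $\sigma$ lies in $O$ and joins a point
$x\in\partial B^-$ to $c(x)$. Since $n\geq3$, we can move $x$ slightly so that
$x,c(x)\notin Y$, and then perturb the path so that $\sigma$ misses $Y$. A path of
rotations straightens $\sigma$, so $\Delta\setminus\sigma$ is diffeomorphic to
$\RR^{n-1}\times[0,1]$.

The sets $c^\nu(\Delta\setminus\sigma)$, $\nu\in\ZZ$, are attached end to end and
are otherwise disjoint. Their union $\Omega$ is open and simply connected, and
$\la c\ra$ acts on it freely and properly discontinuously. The quotient is obtained
by gluing the two ends of $\RR^{n-1}\times[0,1]$. By the uniqueness of gluing
\cite[Chap.~8, \S2]{Hi}, it is diffeomorphic to the mapping torus of an orientation
preserving diffeomorphism of $\RR^{n-1}$. Such a diffeomorphism is isotopic to the
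identity, so the quotient is diffeomorphic to $\RR^{n-1}\times\RR/\ZZ$. Passing to
universal covers, and reversing $\RR$ if necessary, we see that
$K=S\setminus\Omega$ is a slit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}}
Let $f\neq1$. By a theorem of Brown and Kister \cite{BK}, an orientation preserving
homeomorphism of a connected oriented manifold preserves each component of the
complement of its fixed point set. Let $U$ be such a component for $f$, and choose
$z,z'\in U$ in different orbits of $f$.

Join $z'$ to $z$ and to $f(z)$ by smooth paths $\lambda_1$ and $\lambda_2$ in $U$.
We can arrange that $f(\lambda_i)\cap\lambda_i=\emptyset$. Indeed, the equation
$f\lambda_i(y)=\lambda_i(y')$ has no solution with $y=y'$, and none in which both
parameters are endpoints. The other pairs $(y,y')$ are excluded by general
position, exactly as in Appendix \ref{s:arcs}, because $n>2$.

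Choose connected open neighborhoods $O_i$ of $\lambda_i$, so thin that
$$f(O_i)\cap O_i=\emptyset$$
and that $O^*=O_1\cup fO_1\cup O_2\cup f^{-1}O_2$ is not dense in $S$. Choose balls
$$B^-\subset O_1\cap O_2,\qquad B^+\subset O_1\cap f^{-1}O_2,$$
around $z'$ and $z$ respectively. Then $B^+$ misses $O_2$ and $fB^+$ misses $O_1$,
so both miss $B^-$. Take $b\in G$ with $b(S\setminus\Int B^-)=B^+$, and consider
the system in one variable
$$W_1(\alpha)=b\alpha,\qquad W_2(\alpha)=fb\alpha.$$
Thus $c_1=b$ and $c_2=fb$. We claim that this system is admissible.

Applying Lemma \ref{lemma:dumbbell} first to $c_2$ and then to $c_1$, we get slits
\begin{align*}
K_2&\subset\Int B^-\cup\sigma_2\cup\Int fB^+\subset O_2,\\
K_1&\subset\Int B^-\cup\sigma_1\cup\Int B^+\subset O_1,
\end{align*}
where $\sigma_1$ misses $\sigma_2\cup f^{-1}\sigma_2$. Invariance of the slits
gives $bK_2=f^{-1}K_2$ and $c_2K_1=fK_1$.

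Suppose $x\in K_1\cap K_2$. Since $x\in O_1\cap O_2$, it lies neither in $B^+$ nor
in $fB^+$. As $\sigma_1$ misses $\sigma_2$, it follows that $x\in\Int B^-$, and so
$b(x)\notin B^+$. Now
$$b(x)\in K_1\cap f^{-1}K_2\subset O_1\cap f^{-1}O_2,$$
so $b(x)$ lies neither in $B^-$ nor in $f^{-1}B^-$. This leaves
$b(x)\in\sigma_1\cap f^{-1}\sigma_2$, which is empty. Hence
$K_1\cap K_2=\emptyset$.

The set $bK_2\subset f^{-1}O_2$ misses $B^-$, so
$b^\nu K_2\subset B^+\subset f^{-1}O_2$ for $\nu\geq2$. Thus $b^\nu K_2$ misses
$K_2$ for all $\nu\geq1$, and $\xX_1=\{K_2\}$ is separated for $(c_1,K_1)$. Since
$K_2$ misses $B^+$, its negative iterates lie in $B^-$. So its whole $c_1$-orbit
lies in $O^*$.

In the same way $c_2^\nu K_1\subset fO_1$ and $c_2^{-\nu}K_1\subset B^-$ for
$\nu\geq1$. So $\xX_2=\{K_1\}$ is separated for $(c_2,K_2)$, and the $c_2$-orbit of
$K_1$ lies in $O^*$.

The set $S\setminus O^*$ is uncountable. It therefore has an infinite subset $Q_1$
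whose points lie in distinct $c_1$-orbits and in distinct $c_2$-orbits. These
points are outside both slits, so they are periodic for neither map. Conditions
(A1) and (A2) follow, and the claim is proved.

By Proposition \ref{prop:solve} there is $\alpha\in G$ with $b\alpha\sim h^{-1}$
and $fb\alpha\sim g$. The required factorisation is
$f=(fb\alpha)(b\alpha)^{-1}$. \qed

\subsection{Proof of Corollary \ref{cor:words}}
For (1), apply Theorem \ref{thm:main} to the single word $w$, or to the independent
words $x_1,\dots,x_d,w$. Then conjugate $\rho$ so that $\rho(w)$ is the given
element.

For (2), the dilation is mobile, so $C^2\supset G\setminus\{1\}$ by Theorem
\ref{thm:product}. A rotation exchanging $0$ and $\infty$ conjugates the dilation
to its inverse, so $1\in C^2$ as well.

For (3), evaluate $v$ and $w$ on the Schottky generators of Subsection
\ref{ss:schottky}. The values are conjugate to dilations, hence mobile. The sets
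$v(G)$ and $w(G)$ are invariant under conjugation and contain $1$, so Theorem
\ref{thm:product} gives $v(G)w(G)=G$. If $w$ is an $m$-th power with $m\geq2$, then
$w(G)^{\pm1}$ consists of $m$-th powers. By Subsection \ref{ss:converse} these do
not exhaust $G$. \qed

\appendix

\section{Translation arcs through prescribed points}
\label{s:arcs}

We prove Lemma \ref{lemma:arc}. Put $N=(r+1)L$. The points which are not periodic
of period at most $N$ form an open invariant set, whose components are permuted by
$f$. Since $f$ is $N$-mobile, one component $U$ is invariant. Choose
$z_0,\dots,z_m\in U$ in distinct orbits.

Call $\sigma:\RR\to U$ \emph{equivariant} if $\sigma(y+1)=f\sigma(y)$. There is an
equivariant immersion with
$$\sigma(0)=z_0,\qquad\sigma(y_{s,t})=f^{tL}(z_s).$$
To get one, prescribe it near $0$ and near the $y_{s,t}$, use equivariance near
$1$, and join the pieces inside the connected open set $U$.

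Let $Z=\ZZ\cup\bigcup_{s,t}(y_{s,t}+\ZZ)$. The values of $\sigma$ on $Z\cap[0,L]$
are the points $f^\nu(z_0)$ with $0\leq\nu\leq L$ and the points $f^{tL+\nu}(z_s)$
with $0\leq\nu<L$. They are distinct, by the choice of $N$ and of the $z_s$. So for
small $\epsilon>0$ the immersion $\sigma$ is injective on $Z'\cap[0,L]$, where $Z'$
is the closed $\epsilon$-neighborhood of $Z$.

Consider the Baire space of equivariant immersions $\RR\to U$ which agree with
$\sigma$ on $Z'$. We claim that a generic element, still denoted by $\sigma$, is
injective on $[0,L]$. Let $y\neq y'$ be points of $[0,L]$. If $y-y'\in\ZZ$, then
$\sigma(y)\neq\sigma(y')$ because $U$ has no periodic point of period at most $L$.
If both points are in $Z'$, there is nothing to prove. By symmetry it remains to
treat
$$\Pi=\{(y,y')\in[0,L]^2\mid y\notin Z',\ y-y'\notin\ZZ\}.$$
Near a pair in $\Pi$, an $n$-parameter family of equivariant perturbations
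supported close to $y+\ZZ$ translates $\sigma(y)$ in a chart and leaves
$\sigma(y')$ unchanged. Since $n>2$, Sard's theorem shows that for almost every
parameter there is no coincidence $\sigma(y)=\sigma(y')$ near that pair. Hence the
absence of coincidences on a given compact subset of $\Pi$ is an open and dense
condition. As $\Pi$ is a countable union of compact sets, the claim follows.

It remains to thicken $\sigma$. Near $(0,0)\in\RR^{n-1}\times\RR$ choose an
orientation preserving local diffeomorphism $E_0$ with $E_0(0,y)=\sigma(y)$. Near
$(0,1)$ put $E_1=fE_0\tau^{-1}$, which also preserves orientation. We work in a
stereographic chart containing $\sigma([0,1])$. The $(n-1)$-frames which complete a
given nonzero vector to a positive basis form a connected set. So there is a smooth
family $A(y)$ of such frames for $\sigma'(y)$, which equals $D_xE_0(0,y)$ near
$y=0$ and $D_xE_1(0,y)$ near $y=1$.

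Patch $E_0$, $E_1$ and $(x,y)\mapsto\sigma(y)+A(y)x$ by a partition of unity in
$y$. On the overlaps these maps have the same $1$-jet along the axis $x=0$, so the
result $E$ is an orientation preserving local diffeomorphism along
$\{0\}\times[0,1]$. Extend it to a neighborhood of the axis by the rule
$E\tau=fE$. It is injective on the compact segment $\{0\}\times[0,L]$, and hence it
is an embedding of $B_\eta\times(0,L)$ for small $\eta$. Finally,
$E(0,y_{s,t})=f^{tL}(z_s)=f^{tL}E(0,y_{s,0})$. \qed

\section{Glossary}

\noindent
\begin{tabular}{@{}lp{0.76\textwidth}@{}}
$F$ & the free group on $x_1,\dots,x_d$\\
$\hat f$ & the conjugate of $f$ given by Proposition \ref{prop:visits}\\
$G$ & the identity component of $\Diff(S)$, where $S=S^n$ and $n\geq3$\\
$H$ & the diffeomorphisms of $\DD$ isotopic to the identity with compact support
in the interior\\
$I_i$, $J_i$, $p_i$, $u_j$ & the data of a system, see Section \ref{s:systems}\\
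$K_i$, $P_i$ & a slit of $c_i$, and a thin ball around it\\
$Q_p$, $\xX_i$ & see Definition \ref{def:admissible}\\
$\tau$ & the unit translation of $\RR^{n-1}\times\RR$\\
$|\theta|$, $\theta_*\beta$ & the image of a parametrised ball, and the copy of
$\beta\in H$ supported in it
\end{tabular}

\end{document}
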